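# The boundaries of the Macdonald Gelfand–Tsetlin and Young graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $q,t\in(-1,1)$ we determine exactly when the normalized Macdonald Laurent polynomials $P_{\lambda(N)}(x_1,\dots,x_k,1^{N-k})/P_{\lambda(N)}(1^N)$ converge, and we compute the limits. This gives the Macdonald analogues of the Edrei–Voiculescu and Vershik–Kerov theorems. We deduce the Martin boundary of the Young graph with Macdonald edge multiplicities, and with it a new proof of Kerov's conjecture. We also find the boundary of the Gelfand–Tsetlin graph for every geometric specialization, with ratio unrelated to $q$ and $t$.

## 1. Introduction

### 1.1. The problem

Fix $q,t\in(-1,1)$. Let $\mathbb{GT}_N$ be the set of signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$. Put $|\lambda|=\sum\lambda_i$ and $\|\lambda\|=\sum|\lambda_i|$. Let $\lambda^+$ and $\lambda^-$ be the partitions formed by the positive entries and by the absolute values of the negative entries. For $\mu\in\mathbb{GT}_{N-1}$, write $\mu\prec\lambda$ if $\lambda_i\ge\mu_i\ge\lambda_{i+1}$ for all $i$.

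The Macdonald Laurent polynomial is a sum over *patterns* $\varnothing=\lambda^{(0)}\prec\lambda^{(1)}\prec\dots\prec\lambda^{(N)}=\lambda$:
$$P_\lambda(x_1,\dots,x_N)=\sum\ \prod_{n=1}^N\psi_{\lambda^{(n)}/\lambda^{(n-1)}}\,x_n^{w_n},\qquad w_n=|\lambda^{(n)}|-|\lambda^{(n-1)}|.\tag{1.1}$$
The weights $\psi$ are positive and are recalled in §2.

Given positive numbers $a_1,a_2,\dots$, let $\mathbb P_\lambda$ be the probability measure on patterns proportional to the terms of (1.1) at $x_n=a_n$. A law on infinite patterns is *Gibbs* (or central) if, for every $N$, its first $N$ levels have conditional law $\mathbb P_{\lambda^{(N)}}$ given $\lambda^{(N)}$.

A sequence $\lambda(N)\in\mathbb{GT}_N$ is *regular* if the finite-dimensional distributions of $\mathbb P_{\lambda(N)}$ converge to probability distributions. The limit is then Gibbs. Throughout, $N$ may run over any infinite set of positive integers. The boundary problem is to find the extreme Gibbs measures (the minimal boundary), and the regular sequences and their limits (the Martin boundary).

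### 1.2. Previous results

For $q=t$ and $a_n\equiv1$, this is the classification of the characters of $U(\infty)$, due to Edrei, Voiculescu and Vershik–Kerov [Ed, Vo, VK]. Okounkov and Olshanski [OO] extended it to Jack polynomials. Gorin [G1] treated $q=t$ with geometric $a_n$.

For $q\ne t$, the known solutions concern the principal specialization $a_n=t^{\pm(n-1)}$, where $P_\lambda(a_1,\dots,a_N)$ has a product formula. They are due to Cuenca [Cu] for $t=q^m$ with $m\in\mathbb N$, to Olshanski [Ol] for $q,t\in(0,1)$, and to Van Peski [VP] for $q=0$.

For the Young graph with Macdonald multiplicities, Matveev [Mat] found the minimal boundary, proving Kerov's conjecture. When $a_n\equiv 1$, his theorem describes the extreme Gibbs measures supported on nonnegative signatures. Gorin [G2] recently proved the law of large numbers for the extreme measures on the Young graph, for $0\le q,t<1$, as conjectured in [BP]. Neither result treats arbitrary sequences of diagrams. The Martin boundary is known in the Jack case [KOO], and [G2, §1.3] notes that attempts to adapt the known Martin boundary methods to the Macdonald case had not succeeded.

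### 1.3. Results

Put
$$H(z)=\frac{(tz;q)_\infty}{(z;q)_\infty}=\sum_{k\ge0}h_kz^k,\qquad h_k=\frac{(t;q)_k}{(q;q)_k}.$$
The $h_k$ lie between two positive constants, so $zH'(z)/H(z)$ is an increasing bijection $[0,1)\to[0,\infty)$. Denote its inverse by $z(\alpha)$.

Let $\Omega$ be the set of $\omega=(\alpha^\pm,\beta^\pm,\gamma^\pm)$, where $\alpha^\pm,\beta^\pm$ are nonincreasing summable sequences of nonnegative numbers, $\gamma^\pm\ge0$, and $\beta_1^++\beta_1^-\le1$. Put $\delta^\pm=\gamma^\pm+\sum_i(\alpha_i^\pm+\beta_i^\pm)$ and $\|\omega\|=\delta^++\delta^-$. Define the probability generating function
$$\Phi_\omega(x)=\prod_{\pm}e^{\gamma^\pm(x^{\pm1}-1)}\prod_{i\ge1}\bigl(1+\beta_i^\pm(x^{\pm1}-1)\bigr)\frac{H(z(\alpha_i^\pm)x^{\pm1})}{H(z(\alpha_i^\pm))}.\tag{1.2}$$
Call $\lambda(N)$ a *Vershik–Kerov (VK) sequence* with limit $\omega$ if, for all $i$,
$$\lambda^\pm_i/N\to\alpha_i^\pm,\qquad(\lambda^\pm)'_i/N\to\beta_i^\pm,\qquad|\lambda^\pm|/N\to\delta^\pm .$$
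Every sequence with $\|\lambda(N)\|=O(N)$ has a VK subsequence, and every $\omega\in\Omega$ is the limit of a VK sequence.

**Theorem A.** *Let $a_n\equiv1$.*

1. *For each $\omega\in\Omega$ there is a unique Gibbs measure $\mathbb P^\omega$ under which the $w_n$ are i.i.d. with generating function $\Phi_\omega$. The map $\omega\mapsto\mathbb P^\omega$ is a bijection onto the set of extreme Gibbs measures.*
2. *The following are equivalent:*
   - *(i) $\lambda(N)$ is a VK sequence;*
   - *(ii) $\lambda(N)$ is regular;*
   - *(iii) $P_{\lambda(N)}(x,1^{N-1})/P_{\lambda(N)}(1^N)$ converges pointwise on the unit circle $\mathbb T$ to a continuous function.*

   *If the VK limit is $\omega$, then $\mathbb P_{\lambda(N)}\to\mathbb P^\omega$, and for each $k$, uniformly on $\mathbb T^k$,*
$$\frac{P_{\lambda(N)}(x_1,\dots,x_k,1^{N-k})}{P_{\lambda(N)}(1^N)}\longrightarrow\Phi_\omega(x_1)\cdots\Phi_\omega(x_k).\tag{1.3}$$
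3. *$\mathbb P^\omega$-almost every pattern is a VK sequence with limit $\omega$.*

Part 1 can be restated as follows. Let $f=\sum_{n\in\mathbb Z}c_nx^n$ be a probability generating function. Then $f(x_1)\cdots f(x_N)$ is a nonnegative combination of the $P_\lambda$ for every $N$ if and only if $f=\Phi_\omega$ for some $\omega$. For $q=t$ this is Edrei's theorem on doubly infinite totally positive sequences.

For partitions $\mu\subset\nu$, let $D(\nu/\mu)$ be the sum, over all ways to grow $\mu$ into $\nu$ one cell at a time, of the product of the weights $\psi$. Put $D(\nu)=D(\nu/\varnothing)$. Let $\Lambda$ be the real algebra of symmetric functions, let $Q_\mu$ be the basis dual to $P_\mu$, and let $g_k=Q_{(k)}$.

**Theorem B.** *Let $\nu=\nu(n)$ be partitions of size $n\to\infty$. The Martin kernels $D(\nu/\mu)/D(\nu)$ converge for all $\mu$ if and only if all the limits $\alpha_i=\lim\nu_i/n$ and $\beta_i=\lim\nu_i'/n$ exist. The limit is $\rho_{\alpha,\beta}(Q_\mu)$, where $\rho_{\alpha,\beta}:\Lambda\to\mathbb R$ is the homomorphism given by*
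$$\sum_k\rho_{\alpha,\beta}(g_k)x^k=e^{\gamma x}\prod_i(1+\beta_ix)\,H(\alpha_ix/h_1),\qquad\gamma=1-\sum_i(\alpha_i+\beta_i).\tag{1.4}$$

Our proofs do not use the theorems of [Mat] or [G2]. Kerov's conjecture and the almost sure law of large numbers follow from Theorem B for all $q,t\in(-1,1)$; see Corollary 8.1.

**Theorem C.** *Suppose $a_{n+1}\le ra_n$ for all $n$, where $r<1$. Then $\lambda(N)$ is regular if and only if $\lambda_i(N)$ has a finite limit $\nu_i$ for every $i$. The limiting measure depends only on $\nu$. This gives a bijection between the integer sequences $\nu_1\ge\nu_2\ge\cdots$ and the extreme Gibbs measures.*

The reflection $\lambda\mapsto(-\lambda_N,\dots,-\lambda_1)$ inverts the variables. Theorems A and C therefore solve the boundary problem for every geometric progression $a_n$. Theorem C contains the classifications for the Gelfand–Tsetlin graph in [G1, Cu, Ol, VP], though not their explicit formulas.

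### 1.4. Method

There is no general product formula for $P_\lambda(1^N)$, so we work with the locality of the weights $\psi$. We determine $P_\lambda(1^N)$ up to a factor $e^{o(N)}$. An entropy inequality, together with the symmetry of $P_\lambda$, turns this rough estimate into the exact limit (1.3).

Several ingredients have precedents. The comparison of $g_k$ with $g_1^k/k!$ on distant cells in §3 is an idea of Matveev [Mat]; the new point is that the hook formula makes it work for every diagram without long rows or columns. De Finetti's theorem is used in a similar way in [GK]. Step 2 of §6 imitates Szegő's lower bound for Toeplitz determinants. Estimate (9.2) makes a bound from [G1, Cu] uniform in the level.

## 2. Preliminaries

Constants $C$ may change from line to line and depend only on $q,t$ unless stated otherwise. Put $\vartheta=\max(|q|,|t|,1/2)$ and $0^0=1$. Let $K_{\lambda,w}$ be the coefficient of $x^w$ in $P_\lambda$. Let $\hat\lambda$ denote $\lambda$ with its first entry deleted.

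### 2.1. Macdonald polynomials

We use three facts from [Mac, Ch. VI, §§6, 7, 9]. For integers $l,m\ge0$ put
$$\phi_l(m)=\log\frac{(q^mt^{l+1};q)_\infty}{(q^{m+1}t^l;q)_\infty},\qquad\text{so that}\quad|\phi_l(m)|\le C\vartheta^{l+m}.$$

**Branching.** For $\mu\prec\lambda\in\mathbb{GT}_N$ we have $\log\psi_{\lambda/\mu}=\sum_{1\le i\le j<N}\Delta_{ij}$, where
$$\Delta_{ij}=\phi_{j-i}(\mu_i-\mu_j)+\phi_{j-i}(\lambda_i-\lambda_{j+1})-\phi_{j-i}(\lambda_i-\mu_j)-\phi_{j-i}(\mu_i-\lambda_{j+1}).\tag{2.1}$$
The polynomial (1.1) is symmetric and $K_{\lambda,\lambda}=1$. The weights are invariant under adding a constant to all entries and under reflection. For partitions they are unaffected by trailing zeros.

**Pieri rules.** We have $\sum_mg_m(x)y^m=\prod_iH(x_iy)$. For $\kappa\in\mathbb{GT}_N$,
$$g_mP_\kappa=\sum_\mu\chi_{\mu/\kappa}P_\mu,\qquad\chi_{\mu/\kappa}=\lim_{A\to+\infty}\psi_{(A,\kappa)/\mu}.$$
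The sum is over $\mu\in\mathbb{GT}_N$ with $\mu_1\ge\kappa_1\ge\mu_2\ge\dots\ge\mu_N\ge\kappa_N$ and $|\mu|=|\kappa|+m$. This expression for $\chi$ follows by comparing the two product formulas in [Mac, VI.6, Example 2].

For the elementary symmetric polynomial $e_m$, the product $e_mP_\kappa$ is a nonnegative combination of $P_\mu$ with $\mu-\kappa\in\{0,1\}^N$. The coefficient of $P_{\kappa+(1^m,0^{N-m})}$ is $1$.

**Orthogonality.** The $P_\lambda$ are orthogonal for
$$\langle F,G\rangle'=\frac1{N!}\int_{\mathbb T^N}F\bar G\prod_{i<j}|H(x_i/x_j)|^{-2},$$
with integration against Haar probability measure. Uniformly in $\lambda$,
$$\log\langle P_\lambda,P_\lambda\rangle'=\sum_{i<j}(\phi_{j-i-1}-\phi_{j-i})(\lambda_i-\lambda_j)=O(N).\tag{2.2}$$

Note that $\mu\in\mathbb{GT}_{N-1}$ and $\lambda\in\mathbb{GT}_N$ interlace exactly when $\lambda^+/\mu^+$ and $\lambda^-/\mu^-$ are horizontal strips.

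**Lemma 2.1 (locality).** *Let $\mu\prec\lambda$.*

*(a) We have $|\log\psi_{\lambda/\mu}|\le C\min(\#\{i:\mu_i\ne\lambda_i\},\#\{j:\mu_j\ne\lambda_{j+1}\})$. If two interlacing pairs differ in $m$ entries, their values of $\log\psi$ differ by at most $Cm$.*

*(b) If $\lambda$ has $m$ zero entries, then $\log\psi_{\lambda/\mu}=\log\psi_{\lambda^+/\mu^+}+\log\psi_{\lambda^-/\mu^-}+O(\vartheta^m)$.*

*(c) We have $\log\psi_{\lambda/\mu}=\log h_{\lambda_1-\mu_1}+\log\psi_{\hat\lambda/\hat\mu}+O(\vartheta^{\mu_1-\lambda_2})$.*

*Proof.* We have $|\Delta_{ij}|\le C\vartheta^{j-i+\mu_i-\mu_j}$, and $\Delta_{ij}=0$ if $\mu_i=\lambda_i$ or $\mu_j=\lambda_{j+1}$. This gives (a).

For (b), compare $\Delta_{ij}$ with the sum of the two terms obtained by replacing every entry $y$ by $\max(y,0)$ and by $\min(y,0)$. They agree unless $\lambda_i>0>\lambda_{j+1}$. The sum of $\vartheta^{j-i}$ over such pairs is $O(\vartheta^m)$.

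For (c), the terms with $i\ge2$ sum to $\log\psi_{\hat\lambda/\hat\mu}$, and $\phi_0(0)-\phi_0(k)=\log h_k$. The remaining terms sum to $O(\vartheta^{\mu_1-\lambda_2})$. ∎

In particular, a horizontal strip with $k$ cells has weight $e^{O(k)}$.

### 2.2. Gibbs measures

We use the following standard facts [Dy]. Every Gibbs measure is a mixture of extreme ones. An extreme measure $\mathbb P$ has trivial tail $\sigma$-algebra, and $\mathbb P_{\lambda^{(N)}}\to\mathbb P$ for $\mathbb P$-almost every pattern.

**Until §9 we take $a_n\equiv1$.** By the symmetry of $P_\lambda$, the $w_n$ are then exchangeable. If $\lambda^{(k)}$ has law $M$, the generating function of $(w_1,\dots,w_k)$ is
$$F_M=\sum_\mu M(\mu)P_\mu(x)/P_\mu(1^k).$$

**Lemma 2.2.** *(a) $F_M$ determines $M$. If $F_{M_j}\to F$ uniformly on $\mathbb T^k$, then $M_j$ converges to a probability measure $M$ with $F_M=F$.*

*(b) A Gibbs measure is extreme if and only if the $w_n$ are i.i.d.*

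*Proof.* (a) By orthogonality, $M(\mu)$ is a fixed multiple of $\langle F_M,P_\mu\rangle'$. So $M_j$ converges pointwise to some $M$ of mass at most $1$. The series $F_M$ converges uniformly. The continuous symmetric function $F-F_M$ is orthogonal to every $P_\mu$, hence is zero. Evaluating at $1^k$ shows that $M$ has mass $1$.

(b) The limiting empirical distribution of the $w_n$ is tail measurable. By de Finetti's theorem, an extreme measure therefore makes them i.i.d. Conversely, i.i.d. laws are extreme among exchangeable laws, and by (a) the law of $(w_n)$ determines the Gibbs measure. ∎

## 3. Diagrams without long rows or columns

For a partition $\nu$ of $n\ge k$, put $T_k(\nu)=K_{\nu,(1^{n-k},k)}/D(\nu)$. Thus
$$\sum_{\mu}\psi_{\nu/\mu}D(\mu)=T_k(\nu)D(\nu),$$
where $\nu/\mu$ runs over horizontal strips with $k$ cells. We have $T_0=T_1=1$, and $T_k\le C^k$ by Lemma 2.1(a).

For a partition $\kappa$ and a vector $w$ of nonnegative integers with sum $|\kappa|$, induction on the length of $w$ gives
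$$\prod_i\min_\nu T_{w_i}(\nu)\le\frac{K_{\kappa,w}}{D(\kappa)}\le\prod_i\max_\nu T_{w_i}(\nu).\tag{3.1}$$
In the $i$th factor, $\nu$ runs over the subdiagrams of $\kappa$ of size $w_1+\dots+w_i$.

**Proposition 3.1.** *Fix $k$. If $n=|\nu|\to\infty$ and $\nu_1+\nu_1'=o(n)$, then $T_k(\nu)\to1/k!$.*

*Proof.* Write a standard tableau as $\varnothing=\nu^0\subset\dots\subset\nu^n=\nu$, and let $s_m$ be the cell added at step $m$. Distances between cells are $\ell^1$ distances. Two cells are *incomparable* if one lies strictly southwest of the other. Put $\pi_m=\dim\nu^{m-1}/\dim\nu^m$, where $\dim$ counts standard tableaux without weights.

*Step 1. For each $\varepsilon>0$, the set $A=\{s_m:\pi_m\ge\varepsilon\}$ has $o(n)$ elements, uniformly over all tableaux.*

Let $s_m=(i,j)$. By the hook formula, $m\pi_m$ is the product of $h/(h-1)$ over the hook lengths $h$ of the other cells of $\nu^m$ in row $i$ and column $j$. The cell $(i,j-a)$, with leg length $l$, contributes
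$$\frac{a+l+1}{a+l}=\frac{a+1}{a}\prod_{b=1}^l\Bigl(1-\frac1{(a+b)^2}\Bigr).$$
Cells in column $j$ are treated in the same way. Hence
$$\pi_m=\frac{ij}{m}\prod_s\bigl(1-|s-s_m|^{-2}\bigr),$$
where $s$ runs over the cells of $\nu^m$ incomparable with $s_m$. Since $ij\le m$, summing logarithms over $A$ gives
$$\sum_{\{s,s'\}\subset A\text{ incomparable}}|s-s'|^{-2}\le n\log(1/\varepsilon).\tag{3.2}$$

Fix integers $M,B$. Remove from $A$ the $o(n)$ cells in the first $MB$ rows or columns, and call the remainder $A'$. For coprime $1\le a,b\le B$, partition $\mathbb Z^2$ into $M$-term progressions with difference $(a,-b)$.

A progression containing $(i,j)\in A'$ lies in $[1,2i]\times[1,2j]$. It therefore lies in the diagram $\nu$ dilated by $2$, which has $4n$ cells. So at most $4n/M$ progressions meet $A'$, and at least $|A'|-4n/M$ pairs of cells of $A'$ lie in a common progression. These pairs are incomparable, and different $(a,b)$ give different pairs. By (3.2),
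$$(|A'|-4n/M)\,M^{-2}\sum_{a,b\le B,\ \gcd(a,b)=1}(a+b)^{-2}\le n\log(1/\varepsilon).$$
The sum diverges as $B\to\infty$. Thus $\limsup|A|/n\le4/M$ for every $M$.

*Step 2. Consecutive cells are usually far apart.*

Fix $B\ge2$. Call $m$ *close* if $|s_m-s_{m'}|\le B$ for some $m<m'<m+k$. Give each tableau probability $\prod_m\psi_{\nu^m/\nu^{m-1}}/D(\nu)$. We claim that the expected number of close indices is $o(n)$.

First consider the uniform measure and read the tableau backwards. Given $\nu^m,\dots,\nu^n$, each possible value of $s_m$ has probability equal to the resulting $\pi_m$. So the conditional probability that $m$ is close and $\pi_m<\varepsilon$ is at most $\varepsilon'=k(2B+1)^2\varepsilon$. For $\eta>0$ and $\varepsilon'<1$, the probability that this happens at least $\eta n$ times is at most $2^n(\varepsilon')^{\eta n}$.

The weighted measure has density at most $C^n$ with respect to the uniform one. Choose $\varepsilon$ so that $2C(\varepsilon')^\eta<1$. By Step 1, with weighted probability tending to $1$ there are at most $\eta n+o(n)$ close indices. This proves the claim.

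*Step 3. Averaging over windows.*

By symmetry, the exponent $k$ in the definition of $T_k$ may be put in any position. So for every $0\le m\le n-k$,
$$T_k(\nu)=\mathbb E\bigl[\psi_{\lambda/\mu}/D(\lambda/\mu)\bigr],\qquad(\mu,\lambda)=(\nu^m,\nu^{m+k}),\tag{3.3}$$
where $\psi_{\lambda/\mu}=0$ unless $\lambda/\mu$ is a horizontal strip. The ratio in brackets is at most $C^k$.

Suppose the cells of $\lambda/\mu$ are at mutual distances greater than $B$. They are then pairwise incomparable, since a skew diagram contains the rectangle spanned by any two comparable cells. So they form a horizontal strip and can be added in all $k!$ orders.

Fix an order. The step adding the cell in row $i$ contributes only terms $\Delta_{ij}$ with this $i$. Each $\phi$-term in (2.1) agrees with the corresponding term for $\psi_{\lambda/\mu}$, unless it involves the row of another cell of the strip. In that case both terms are $O(\vartheta^B)$. The ratio in (3.3) is therefore $(1+O_k(\vartheta^B))/k!$.

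Average (3.3) over $m$. By Step 2, $\limsup|T_k(\nu)-1/k!|=O_k(\vartheta^B)$. Now let $B\to\infty$. ∎

## 4. Vershik–Kerov sequences are regular

In this section $\lambda=\lambda(N)$ is a VK sequence with limit $\omega$, and we prove (1.3). Constants may depend on $\omega$.

### 4.1. Setup

Put $p_j=\beta_j^+$ and $p_{1-j}=1-\beta_j^-$ for $j\ge1$. The sequence $(p_j)_{j\in\mathbb Z}$ is nonincreasing, with limits $1$ and $0$. Subtracting $1$ from all entries of $\lambda(N)$ shifts this sequence, preserves $\alpha^\pm$ and $\gamma^\pm$, and divides $\Phi_\omega$ by $x$. We may therefore assume $p_0>p_1$, that is,
$$\beta_1^++\beta_1^-<1.$$

Take a small $\theta>0$ different from all $\alpha_i^\pm,\beta_i^\pm$. Call a row or column of $\lambda^\pm$ *long* if its parameter exceeds $\theta$. Let $d=d(\theta)$ be one plus the total number of long rows and columns. The function $d$ is integrable at $0$, whereas $1/(\theta\log(1/\theta))$ is not. So we can let $\theta\to0$ along a sequence with
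$$d\,\theta\log(1/\theta)\to0.\tag{4.1}$$

Write $X\lesssim Y$ if $X\le e^{\varepsilon N}Y$ for some $\varepsilon=\varepsilon(\theta,N)\ge0$ with $\lim_\theta\limsup_N\varepsilon=0$. For Laurent series this is meant coefficientwise, with the same $\varepsilon$ for all coefficients. Put $L=\lfloor\theta N\rfloor$ and $N'=N-6L$.

For finite lists $u,v$ and a partition $\kappa$, let $[u;\kappa;v]$ be the diagram whose first columns have lengths $v_1,v_2,\dots$ and whose remaining columns form the diagram with rows $(u,\kappa)$. For large $N$ we can write
$$\lambda^\pm=[u^\pm;\kappa^\pm;v^\pm],$$
where $u^\pm$ and $v^\pm$ correspond to the long rows and columns. Then $u_i^\pm/N\to\alpha_i^\pm$ and $v_j^\pm/N\to\beta_j^\pm$. The *cores* $\kappa^\pm$ fit in an $L\times L$ square. Moreover $|\kappa^\pm|/N\to\gamma_\theta^\pm$, where $\gamma_\theta^\pm\to\gamma^\pm$ as $\theta\to0$.

We need one standard estimate. Let $G$ be $H$, or $1+z$, or $E_r(z)=\sum_{k\le r}z^k/k!$. For $0\le s<\deg G$, with $\deg H=\infty$, put
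$$I_G(s)=\inf_{z}\,(\log G(z)-s\log z),$$
over positive $z$ in the disc of convergence. This function is continuous. For $s>0$ the infimum is attained where $zG'(z)/G(z)=s$, and $I_G'(s)=-\log z$ at that point. If $m/n\to s$, then
$$[z^m]\,G(z)^n=e^{nI_G(s)+o(n)}.\tag{4.2}$$
The left side is a weighted count of $n$-step walks from $0$ to $m$. For $s>0$, (4.2) remains true for the walks that stay within $n^{3/5}$ of the straight line. To see both claims for $s>0$, tilt the steps to have mean $m/n$ and apply the local limit theorem and Chernoff's bound. The case $s=0$ is immediate.

### 4.2. The cores

**Lemma 4.1.** *There are probability generating functions $V_\theta^\pm$, converging to $e^{\gamma^\pm(x-1)}$ as $\theta\to0$, such that*
$$P_{\kappa^\pm}(x_1,\dots,x_N)\lesssim P_{\kappa^\pm}(1^{N'})\prod_{n=1}^NV^\pm_\theta(x_n).$$

*Proof.* Drop the signs and fix an integer $r>\gamma$. By Proposition 3.1, $k!\,T_k(\nu)\to1$ as $\theta\to0$, uniformly over $k\le r$ and over $\nu\subset\kappa$ with $|\nu|\ge\sqrt\theta N$. For smaller $\nu$ we use $k!\,T_k\le(Cr)^k$. Then (3.1) gives
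$$K_{\kappa,w}\lesssim D(\kappa)\prod_i\frac1{w_i!}\qquad\text{if all }w_i\le r,\tag{4.3}$$
whatever the length of $w$.

The reverse inequality holds if, in addition, $w$ begins with $m_0=\min(|\kappa|,\lceil\sqrt\theta N\rceil)$ ones. Summing over such $w$ of length $N'$ gives
$$P_\kappa(1^{N'})\gtrsim D(\kappa)\,[z^{|\kappa|-m_0}]E_r(z)^{N'-m_0}\gtrsim D(\kappa)e^{NI_{E_r}(\gamma)}.$$
Letting $r\to\infty$, we obtain
$$P_\kappa(1^{N'})\gtrsim D(\kappa)e^{N(\gamma-\gamma\log\gamma)}.\tag{4.4}$$

Now let $w$ be arbitrary. Cut each horizontal strip of size $k>r$, from left to right, into $\lfloor k/r\rfloor$ strips of size $r$ and a remainder. For fixed $w$ this operation is injective on tableaux, and each strip that is cut changes the weight by a factor of at most $C^k$. By (4.3),
$$K_{\kappa,w}\lesssim D(\kappa)\prod_i[z^{w_i}]U_r(z),\qquad U_r(z)=E_r(z)+\sum_{k>r}\bigl(C\,(r!)^{-1/(2r)}z\bigr)^k.$$
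This holds for each fixed $r$, hence also for some $r=r(\theta)\to\infty$. Note that $U_r\to e^z$ locally uniformly.

Take $s=\gamma_\theta+\theta$ and $V_\theta(x)=U_r(sx)/U_r(s)$. By homogeneity,
$$P_\kappa(x)\lesssim D(\kappa)\,s^{-|\kappa|}U_r(s)^N\prod_nV_\theta(x_n).$$
Since $\log U_r(s)-\gamma_\theta\log s\to\gamma-\gamma\log\gamma$, the lemma follows from (4.4). ∎

### 4.3. The upper bound

Define
$$Z=P_{\kappa^+}(1^{N'})P_{\kappa^-}(1^{N'})\exp\Bigl(N\sum_{\text{long rows}}I_H(\alpha_i^\pm)+N\sum_{\text{long columns}}I_{1+z}(\beta_j^\pm)\Bigr).$$
Let $\Phi^\theta(x)$ be the product of $V_\theta^+(x)V_\theta^-(1/x)$ and the factors of (1.2) belonging to long rows and columns. The law with generating function $\Phi^\theta$ converges to that of $\Phi_\omega$ as $\theta\to0$.

**Lemma 4.2.** $P_\lambda(x_1,\dots,x_N)\lesssim Z\prod_n\Phi^\theta(x_n)$.

*Proof.* Let $\kappa\in\mathbb{GT}_N$ have positive part $\kappa^+$ and negative part $\kappa^-$. Build $\lambda$ from $\kappa$ by first inserting the rows $u_i^\pm$, shortest first, and then adding the columns $v_j^\pm$. Each operation is one term of a Pieri rule or of its reflection.

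A column has coefficient $1$. Inserting a row changes $O(\sqrt N)$ entries, because a partition of size $O(N)$ has $O(\sqrt N)$ distinct parts. Its coefficient is therefore $e^{O(\sqrt N)}$, by Lemma 2.1(a). All other Pieri terms have nonnegative coefficients, so
$$P_\lambda(x)\lesssim P_\kappa(x)\prod_\pm\prod_ig_{u_i^\pm}(x^{\pm1})\prod_je_{v_j^\pm}(x^{\pm1}).$$

Level $n$ of a pattern with top $\kappa$ has at least $n-2L$ zeros. Splitting the pattern into its positive and negative parts thus changes its weight by a factor $e^{O(L)}$, by Lemma 2.1(b). Hence $P_\kappa(x)\lesssim P_{\kappa^+}(x)P_{\kappa^-}(x^{-1})$, and Lemma 4.1 applies to both factors.

Finally, coefficientwise,
$$g_u(x)\le z^{-u}\prod_nH(zx_n),\qquad e_v(x)\le z^{-v}\prod_n(1+zx_n).$$
Take $z=z(\alpha)$ for a row with parameter $\alpha$, and $z=\beta/(1-\beta)$ for a column with parameter $\beta$. ∎

### 4.4. The lower bound

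**Lemma 4.3.** $P_\lambda(1^N)\gtrsim Z$.

*Proof.* We construct patterns in which the long rows, long columns and cores stay far apart. Put $W=\lfloor N^{2/3}\rfloor$. For each sign, which we omit, choose the following objects indexed by $m=0,\dots,N'$:

- for each long row, a nondecreasing integer path $u_i(m)$ from $L+(d-i)W$ to $u_i-iW$;
- for each long column, a path $v_j(m)$ with steps $0$ or $1$, from $L+(d-j)W$ to $v_j-jW$;
- an arbitrary chain $\kappa(m)$ from $\varnothing$ to $\kappa$ whose steps are horizontal strips.

Require each path to stay within $N^{3/5}$ of the straight line joining its endpoints. For large $N$, consecutive row paths are then at least $2W/3$ apart, and so are consecutive column paths. All the paths exceed $L+2W/3$, and all their steps are $o(W)$. Hence $[u(m);\kappa(m);v(m)]$ is a chain of diagrams whose steps are horizontal strips.

Let $\lambda^{(5L+m)}$ be the signature with these two diagrams as its positive and negative parts. Up to $o(N)$, its number of zeros is bounded below by the linear function of $m$ that equals $3L$ at $m=0$ and $(1-\beta_1^+-\beta_1^--3\theta)N$ at $m=N'$. For small $\theta$ the signature is therefore well defined and has at least $L$ zeros.

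Consider the weight of one step. Lemma 2.1(b) separates the two signs. Applied to either part after subtracting $1$ from its entries, the same lemma splits off the first column. That column has weight $1$, because $P_{(1^k)}=e_k$. We remove all the long columns in this way, and then remove the long rows by Lemma 2.1(c). The step has weight
$$e^{O(d\vartheta^{W/2})}\prod_\pm\psi_{\kappa^\pm(m)/\kappa^\pm(m-1)}\prod_ih_{u_i^\pm(m)-u_i^\pm(m-1)}.$$
The errors are negligible even after $N$ steps, so the sum over our choices factorizes.

The cores contribute $P_{\kappa^\pm}(1^{N'})$. By (4.2), a long row or column with parameter $s$ contributes
$$\exp\Bigl(N(1-6\theta)\,I_G\Bigl(\frac{s-\theta}{1-6\theta}\Bigr)+o(N)\Bigr),$$
with $G=H$ or $G=1+z$. On the relevant range we have $|I_G'(\sigma)|\le C+|\log\sigma|$, since $\beta_1^\pm<1$. So the exponent differs from $NI_G(s)$ by $O(N\theta\log(1/\theta))+o(N)$. By (4.1), the total error is absorbed in $\gtrsim$.

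It remains to complete the pattern at both ends. The levels below $5L$ contribute $P_{\lambda^{(5L)}}(1^{5L})\ge1$. On the last $L$ levels, add the $O(d^2W)$ missing cells to $\lambda^\pm$, at most one per level. By Lemma 2.1(a,b), this costs $e^{O(L)}$. ∎

### 4.5. The exact limit

Let $\mathsf Q_N$ be the law of $(w_1,\dots,w_N)$ under $\mathbb P_\lambda$, and let $\mathsf c_\theta$ be the law with generating function $\Phi^\theta$. Lemmas 4.2 and 4.3 give $\mathsf Q_N\le e^{\varepsilon N}\mathsf c_\theta^{\otimes N}$, where $\lim_\theta\limsup_N\varepsilon=0$.

Relative entropy with respect to a product measure is superadditive over disjoint blocks of coordinates. By exchangeability, the $k$-coordinate marginal $\mathsf Q_{N,k}$ therefore satisfies
$$\lfloor N/k\rfloor\,\mathrm{KL}(\mathsf Q_{N,k}\,\|\,\mathsf c_\theta^{\otimes k})\le\mathrm{KL}(\mathsf Q_N\,\|\,\mathsf c_\theta^{\otimes N})\le\varepsilon N.$$
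Apply Pinsker's inequality, and let $N\to\infty$ and then $\theta\to0$. It follows that $\mathsf Q_{N,k}$ converges in total variation to the product law with generating function $\prod_{i\le k}\Phi_\omega(x_i)$. This is (1.3).

By Lemma 2.2, $\lambda(N)$ is regular, and $\mathbb P^\omega$ exists, is unique and is extreme.

## 5. Three properties of the limits

**Lemma 5.1.** *$\Phi_\omega$ determines $\omega$.*

*Proof.* All factors of (1.2) have nonnegative coefficients. So the outer radius of convergence of $\Phi_\omega$ is $1/z(\alpha_1^+)$, which determines $\alpha_1^+$. Divide by the corresponding factor and repeat. This recovers $\alpha^+$, and $\alpha^-$ is recovered likewise.

After all these factors are removed, the zeros in $\mathbb C\setminus\{0\}$ are the numbers $1-1/p_j$ with $0<p_j<1$. They determine the sequence $(p_j)$ of §4.1 up to a shift, and a shift multiplies the function by a power of $x$. Since $x^ke^{ax+b/x}$ is constant only if $k=a=b=0$, the shift and $\gamma^\pm$ are determined. ∎

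**Lemma 5.2.** *For each $A$, we have $\mathbb P^\omega(|w_1|\le A)\to0$ as $\|\omega\|\to\infty$.*

*Proof.* Suppose this probability is bounded below along a sequence of parameters. Then the largest atom of $w_1$ is bounded below. By (1.2), $w_1$ is a sum of independent integer variables $\xi$, and each $\xi$ has an atom at least as large. This bounds $\gamma^\pm$ and $\alpha_1^\pm$.

The Kolmogorov–Rogozin inequality [Pe, Ch. III] states that
$$\max_j\Pr(w_1=j)\le C\Bigl(\sum_\xi\bigl(1-\max_j\Pr(\xi=j)\bigr)\Bigr)^{-1/2}.$$
It bounds $\sum\alpha_i^\pm$ and $\sum\beta_i^\pm(1-\beta_i^\pm)$. Thus the variance of $w_1$ is bounded. By Chebyshev's inequality, so is its mean $\delta^+-\delta^-$. One of $\beta_1^\pm$ is at most $1/2$, and the corresponding $\delta^\pm$ is bounded. Hence $\|\omega\|$ is bounded. ∎

**Lemma 5.3.** *Suppose that under a Gibbs measure the $w_n$ are i.i.d. with generating function $f(x)=\Phi_\omega(x)\Phi_{\omega'}(1/x)$. Then $\mathbb E\|\lambda^{(N)}\|\le(\|\omega\|+\|\omega'\|)N$.*

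*Proof.* Normalize all polynomials to equal $1$ at $1^N$. By the Pieri rules, the product of $P_\kappa$ with $g_m(x^{\pm1})$ or $e_m(x^{\pm1})$ is a convex combination of $P_\mu$ with $\|\mu\|\le\|\kappa\|+m$.

Take one $\alpha$- or $\beta$-factor of $f$, with parameter $s$, and multiply it over $x_1,\dots,x_N$. The result is a mixture of the $g_m(x^{\pm1})$ or of the $e_m(x^{\pm1})$, in which $m$ has mean $Ns$. This proves the bound for finite products with no exponential factors.

In general, truncate the products and replace $e^{\gamma(x^{\pm1}-1)}$ by $(1+\gamma(x^{\pm1}-1)/j)^j$. Then pass to the limit using Lemma 2.2(a) and Fatou's lemma. ∎

## 6. There are no other extreme measures

Let $\mathbb P$ be an extreme Gibbs measure. The $w_n$ are i.i.d., with some generating function $f=\sum c_nx^n$. We must show that $\|\lambda^{(N)}\|$ grows at most linearly. The difficulty is that $w_n$ records only the difference between the growth of the positive and negative parts.

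Put $\varphi(\lambda)=\mathbb P(\lambda^{(N)}=\lambda)/P_\lambda(1^N)$ for $\lambda\in\mathbb{GT}_N$. Then
$$\sum_{\lambda\in\mathbb{GT}_N}\varphi(\lambda)P_\lambda(x)=f(x_1)\cdots f(x_N).\tag{6.1}$$
Expand both sides in the polynomials $P_\mu(x_1,\dots,x_n)$. Comparing coefficients shows that $(w_{n+1},w_{n+2},\dots)$ is independent of $\lambda^{(n)}$. In particular,
$$\varphi(\mu)c_m=\sum_{\lambda\succ\mu,\ |\lambda|=|\mu|+m}\varphi(\lambda)\psi_{\lambda/\mu}.\tag{6.2}$$
If $\mu$ is obtained by deleting the first or last entry $y$ of $\lambda$, then $\psi_{\lambda/\mu}=1$, and so
$$\varphi(\lambda)\le c_y\,\varphi(\mu).\tag{6.3}$$

*Step 1. The $c_n$ decay exponentially.*

Shift so that $c_0>0$, and let $m,n\ge0$. Any $\lambda\in\mathbb{GT}_2$ with $|\lambda|=m+n$ and $\lambda\succ(0)$ also satisfies $\lambda\succ(m)$. By (6.2) and Lemma 2.1(a), $c_0c_{m+n}\le Cc_mc_n$. Choose $m\ge1$ with $Cc_m\le c_0/2$. Then $c_{n+m}\le c_n/2$ for all $n\ge0$. The negative tail is handled by reflection.

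Thus $f$ is analytic near $\mathbb T$, and $\log|f|$ is integrable on $\mathbb T$. For the rest of this section, constants may depend on $f$.

*Step 2. After a shift, $0<\varphi(0^{n-1})\le C\varphi(0^n)$ for infinitely many $n$.*

The weight in $\langle\cdot,\cdot\rangle'$ is invariant under simultaneous rotation of the variables, so its one-variable marginals are uniform. By (6.1) and Jensen's inequality,
$$\sum_{\lambda\in\mathbb{GT}_N}\varphi(\lambda)^2\langle P_\lambda,P_\lambda\rangle'\ge\langle1,1\rangle'\exp\Bigl(2N\int_{\mathbb T}\log|f|\Bigr).$$
By (2.2), $\sum\varphi(\lambda)^2\ge e^{-C_1N}$ for some $C_1$. Also $\sum\varphi(\lambda)\le1$, since $P_\lambda(1^N)\ge1$. So some $\lambda\in\mathbb{GT}_N$ has $\varphi(\lambda)\ge e^{-C_1N}$.

By (6.3), $\varphi(\lambda)\le\prod_ic_{\lambda_i}$. Choose $B$ such that $c_y<e^{-2C_1}$ for $|y|>B$. At least half the entries of $\lambda$ then lie in $[-B,B]$, so some value $y$ in this interval occurs $m\ge N/(4B+2)$ times. Deleting the other entries by (6.3) gives $\varphi(y^m)\ge e^{-C_1N}\ge e^{-Cm}$.

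One value of $y$ works for infinitely many $N$; shift it to $0$. The sequence $\varphi(0^n)$ is nonincreasing and is at least $e^{-Cn}$ infinitely often. The assertion follows.

*Step 3. The function $f$ factorizes.*

Take $n$ as in Step 2 and condition on $\lambda^{(n)}=0^n$. Then $\lambda^{(n+1)}=(i,0^{n-1},-j)$ with $i,j\ge0$. By Lemma 2.1(a), (6.3) and Step 2, this value has conditional probability at most $Cc_ic_{-j}$. Step 1 now gives
$$\mathbb E\bigl[\|\lambda^{(n+1)}\|\bigm|\lambda^{(n)}=0^n\bigr]\le C.\tag{6.4}$$

Fix $k\le n$. The positive and negative parts of $\lambda^{(n+1)},\dots,\lambda^{(n+k)}$ form two nonnegative patterns of height $k$, and every pair of such patterns corresponds to an interlacing chain. Call their tops $\mu^+,\mu^-\in\mathbb{GT}_k$ and their increments $w_m^\pm$. Thus $w_{n+m}=w_m^+-w_m^-$.

Each of these levels has at least $n-k$ zeros. By Lemma 2.1(b), we can choose $n=n(k)$ so large that, given the tops, the law of the two patterns has density between $1/2$ and $2$ with respect to $\mathbb P_{\mu^+}\otimes\mathbb P_{\mu^-}$. This has two consequences.

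- Under the product measure, $w_1^++w_1^-$ has mean $(|\mu^+|+|\mu^-|)/k$. By (6.4), $\mathbb E(|\mu^+|+|\mu^-|)\le Ck$.
- Under the product measure, the law of $w_1^+-w_1^-$ is the mean of the empirical distribution $\hat c$ of $(w_m^+-w_m^-)_{m\le k}$. Its $\ell^1$ distance from $c=(c_j)$ therefore has expectation at most $2\,\mathbb E\|\hat c-c\|_1$. This tends to $0$ as $k\to\infty$, because the $w_{n+m}$ remain i.i.d. with law $c$ under the conditioning on $\lambda^{(n)}$.

By Markov's inequality, there are deterministic $\mu^\pm(k)$ of size $O(k)$ for which the law of $w_1^+-w_1^-$ under the product measure tends to $c$. Pass to a subsequence on which both are VK sequences. By (1.3), $f(x)=\Phi_\omega(x)\Phi_{\omega'}(1/x)$ for some $\omega,\omega'$.

*Step 4. Conclusion.*

Lemma 5.3 and Fatou's lemma give
$$\liminf_N\|\lambda^{(N)}\|/N<\infty\quad\text{almost surely.}\tag{6.5}$$
This statement is unaffected by shifts. Choose a pattern for which it holds and for which $\mathbb P_{\lambda^{(N)}}\to\mathbb P$. That pattern has a VK subsequence, so $\mathbb P$ is one of the measures constructed in §4. Together with Lemma 5.1, this proves part 1 of Theorem A.

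Taking mixtures, we also see that (6.5) holds for every Gibbs measure.

## 7. The Vershik–Kerov conditions are necessary

We first show that the norm of a signature rarely jumps by a large factor between consecutive levels.

**Lemma 7.1.** *There is an integer $M=M(q,t)$ such that, for all $\lambda\in\mathbb{GT}_N$ and all integers $R\ge1$ and $1\le n<N$,*
$$\mathbb P_\lambda\bigl(\|\lambda^{(n)}\|\le Rn,\ \|\lambda^{(n+1)}\|>(2M+1)Rn\bigr)\le2^{1-n}.$$

*Proof.* By interlacing, this event forces $\lambda_1^{(n+1)}>MRn$ or $\lambda_{n+1}^{(n+1)}<-MRn$. By reflection, it suffices to bound by $2^{-n}$ the probability of
$$E=\{\|\lambda^{(n)}\|\le Rn,\ \lambda_1^{(n+1)}>MRn\}.$$

Condition on all entries except $y_m=\lambda_1^{(m)}$ for $m\le n$, and suppose $E$ is still possible. Then $\lambda_2^{(m)}\le Rn$ for $m\le n+1$. So every nondecreasing sequence $(y_m)$ in $[Rn,MRn]$ is admissible, and there are at least $((M-1)R)^n$ of these.

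The event $E$ requires a nondecreasing sequence in $[-Rn,Rn]$. There are at most $\binom{2Rn+n}{n}\le(3eR)^n$ of those. By Lemma 2.1(a), the weights of any two admissible sequences differ by a factor of at most $C^n$. Take $M-1\ge6eC$. ∎

*End of the proof of Theorem A.* We have proved (i)⇒(ii), and (ii)⇒(iii) is clear. Assume (iii). By Lévy's continuity theorem, the law of $w_1$ under $\mathbb P_{\lambda(N)}$ converges. It suffices to prove $\|\lambda(N)\|=O(N)$, since then (1.3) and Lemma 5.1 show that all subsequential VK limits coincide.

Suppose instead that $\|\lambda(N)\|/N\to\infty$ along a subsequence. By tightness, exchangeability and Lemma 2.2(a), we may assume that $\mathbb P_{\lambda(N)}$ converges to a Gibbs measure $\mathbb P$. Fix $A$ such that
$$\mathbb P_{\lambda(N)}(|w_1|>A)<1/4\quad\text{for all }N.\tag{7.1}$$
By (6.5) and Lemma 5.2, there is an integer $R$ such that
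$$\mathbb P\bigl(\liminf_n\|\lambda^{(n)}\|/n<R\bigr)>3/4,\qquad\text{and}\qquad\mathbb P^\omega(|w_1|>A)>3/4\ \text{ whenever }\|\omega\|\ge R.$$

Call $\mu\in\mathbb{GT}_n$ *critical* if $Rn\le\|\mu\|\le(2M+1)Rn$. Any sequence of critical signatures of growing length has a VK subsequence with $\|\omega\|\ge R$. So by §4 there is $n_0\ge5$ such that $\mathbb P_\mu(|w_1|>A)>1/2$ for every critical $\mu$ of length at least $n_0$.

Choose $n_1$ so that, with $\mathbb P$-probability greater than $3/4$, some $n\in[n_0,n_1]$ has $\|\lambda^{(n)}\|\le Rn$. The same holds under $\mathbb P_{\lambda(N)}$ for large $N$, while $\|\lambda(N)\|>RN$. Consider the highest level $n$ with $\|\lambda^{(n)}\|\le Rn$. Level $n+1$ is critical unless the event of Lemma 7.1 occurs at $n$. These events, over all $n\ge n_0$, have total probability at most $1/8$.

So with probability greater than $1/2$, the pattern has a critical level above $n_0$. Condition on the highest critical level and its value $\mu$. The pattern below it has law $\mathbb P_\mu$. Hence $\mathbb P_{\lambda(N)}(|w_1|>A)>1/4$, contradicting (7.1). This proves part 2.

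Part 3 follows, because $\mathbb P^\omega$-almost every pattern is a regular sequence with limit $\mathbb P^\omega$. ∎

## 8. The Young graph: proof of Theorem B

We use Macdonald's scalar product on $\Lambda$. The number $\langle g_kQ_\mu,P_\nu\rangle$ equals $\psi_{\nu/\mu}$ if $\nu/\mu$ is a horizontal strip with $k$ cells, and is $0$ otherwise [Mac, VI (6.24)]. Hence $\langle g_{w_1}g_{w_2}\cdots,P_\nu\rangle=K_{\nu,w}$.

For $|\nu|=n$ and $u\in\Lambda$ homogeneous of degree $k\le n$, put
$$\mathcal L_\nu(u)=\langle ug_1^{n-k},P_\nu\rangle/D(\nu).$$
The Martin kernel is $\mathcal L_\nu(Q_\mu)$. Assume the row and column frequencies of $\nu$ converge, and put $\rho=\rho_{\alpha,\beta}$. We show that $\mathcal L_\nu(u)\to\rho(u)$.

Call $u$ *positive* if $\langle uQ_\mu,P_\lambda\rangle\ge0$ for all partitions $\mu,\lambda$. Products of positive elements are positive. Every $u$ of degree $k\ge1$ is a linear combination of products of the $g_i$, so Lemma 2.1(a) shows that $Bg_1^k\pm u$ is positive for large $B$. Since $\mathcal L_\nu(g_1^k)=\rho(g_1^k)=1$, it suffices to prove
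$$\limsup\mathcal L_\nu(u)\le\rho(u)\quad\text{whenever $u$ and $g_1^k-u$ are positive.}\tag{8.1}$$

Let $s$ be the reciprocal of a large integer. Put $N=n/s$ and $\Pi=(\sum_{i\ge0}g_i)^N$, so that $\langle\Pi,P_\mu\rangle=P_\mu(1^N)$.

*Step 1. Applying Theorem A.*

Suppose $|\mu|/N\to s'\in(0,s]$, and that the frequencies of $\mu$, relative to $|\mu|$, tend to $(\tilde\alpha,\tilde\beta)$. The number $\langle g_{k_1}\cdots g_{k_m}\Pi,P_\mu\rangle$ is a coefficient of $P_\mu(x_1,\dots,x_m,1^N)$. By (1.3), the ratio $\langle u\Pi,P_\mu\rangle/\langle\Pi,P_\mu\rangle$ therefore tends to $(s')^k\tilde\rho(u)$, where $\tilde\rho$ is the homomorphism with
$$\sum_m\tilde\rho(g_m)x^m=e^{\tilde\gamma x}\prod_i\Bigl(1+\frac{\tilde\beta_ix}{1-s'\tilde\beta_i}\Bigr)H\Bigl(\frac{z(s'\tilde\alpha_i)}{s'}x\Bigr).$$
Since $z(\alpha)=\alpha/h_1+O(\alpha^2)$, taking logarithms shows that $\tilde\rho(u)=\rho_{\tilde\alpha,\tilde\beta}(u)+O(s)$, uniformly in the frequencies. In particular $\rho(u)\ge0$.

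The value $\rho_{\alpha,\beta}(u)$ is a polynomial in the sums $\sum\alpha_i^m$ and $\sum\beta_i^m$ with $m\ge2$. It is therefore continuous under coordinatewise convergence of the frequencies. By compactness, for each $\varepsilon\in(0,1/2)$ there is $\eta\in(0,\varepsilon)$ such that, for all small $s$ and then all large $n$,
$$\langle u\Pi,P_\mu\rangle\le s^k(\rho(u)+\varepsilon)\langle\Pi,P_\mu\rangle\qquad\text{for }\mu\subset\nu,\ |\nu/\mu|\le\eta n.$$

Put $j=\lfloor\eta n/k\rfloor$. Use this bound repeatedly in the identity
$$\langle u^i\Pi,P_\nu\rangle=\sum_\mu\langle u^{i-1}Q_\mu,P_\nu\rangle\langle u\Pi,P_\mu\rangle.$$
By positivity, we obtain
$$\langle u^j\Pi,P_\nu\rangle\le s^{kj}(\rho(u)+\varepsilon)^jP_\nu(1^N).\tag{8.2}$$

*Step 2. An upper bound for $\mathcal L_\nu(u^j)$.*

By (3.1),
$$P_\nu(1^N)\le D(\nu)s^{-n}\Bigl(1+s+\sum_{i\ge2}(Cs)^i\Bigr)^N\le D(\nu)s^{-n}e^{n+O(sn)}.$$
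Keeping only the terms of $\Pi$ formed from $g_0$ and $g_1$ gives
$$\langle u^j\Pi,P_\nu\rangle\ge\binom N{n-kj}D(\nu)\mathcal L_\nu(u^j).$$
By Stirling's formula, the binomial coefficient is at least $s^{kj-n}(1-\eta)^{kj}e^{n-O(sn)-o(n)}$. Combining these bounds with (8.2),
$$\mathcal L_\nu(u^j)\le e^{O(sn)+o(n)}(1-\eta)^{-kj}(\rho(u)+\varepsilon)^j.\tag{8.3}$$

*Step 3. A lower bound for $\mathcal L_\nu(u^j)$.*

Let $M=\lfloor n/k\rfloor$. Give each word in $\{0,1\}^M$ with $i$ ones the weight $\mathcal L_\nu(u^i(g_1^k-u)^{M-i})$. This defines an exchangeable probability law. Let $S$ be the number of ones. Then $\mathbb ES/M=\mathcal L_\nu(u)$, and by Jensen's inequality
$$\mathcal L_\nu(u^j)=\mathbb E\,\frac{S(S-1)\cdots(S-j+1)}{M(M-1)\cdots(M-j+1)}\ge\bigl(\mathcal L_\nu(u)-j/M\bigr)_+^j.$$
Together with (8.3), this gives
$$\limsup\mathcal L_\nu(u)\le\eta+e^{O(ks/\eta)}(1-\eta)^{-k}(\rho(u)+\varepsilon).$$
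Let $s\to0$ and then $\varepsilon\to0$. This proves (8.1).

For the converse, every sequence of diagrams has a subsequence with convergent frequencies. The function (1.4) determines $(\alpha,\beta)$, by the argument of Lemma 5.1. So convergence of the kernels forces convergence of the frequencies. ∎

**Corollary 8.1.** *Let $\rho:\Lambda\to\mathbb R$ be a homomorphism with $\rho(g_1)=1$ and $\rho(Q_\mu)\ge0$ for all $\mu$. Then $\rho=\rho_{\alpha,\beta}$ for a unique $(\alpha,\beta)$. Consider the random growing diagram in which a path $\varnothing=\nu^0\subset\dots\subset\nu^n$ has probability $\rho(Q_{\nu^n})\prod_m\psi_{\nu^m/\nu^{m-1}}$. Its row and column frequencies converge almost surely to $(\alpha,\beta)$.*

*Proof.* For each $\mu$, the sequence $\mathcal L_{\nu^n}(Q_\mu)$ is a bounded reverse martingale with mean $\rho(Q_\mu)$. By Theorem B, the frequencies converge almost surely to a random $(\alpha,\beta)$, and $\rho=\mathbb E\rho_{\alpha,\beta}$. Since $\rho(u^2)=\rho(u)^2$, each $\rho_{\alpha,\beta}(u)$ has variance zero. ∎

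## 9. Geometric specializations: proof of Theorem C

Now assume $a_{n+1}\le ra_n$ with $r<1$. Constants may depend on $r$. Let $\mathbf e_l$ be the $l$th coordinate vector, and put $\lambda^{[k]}=(\lambda_1,\dots,\lambda_k)$.

**Lemma 9.1.** *If $\mu$ and $\mu-\mathbf e_l$ lie in $\mathbb{GT}_n$, and $b_1,\dots,b_n>0$, then*
$$P_\mu(b)\le C(b_l+\dots+b_n)P_{\mu-\mathbf e_l}(b).$$

*Proof.* In a pattern with top $\mu$, let $s\ge l$ be the first level with $\lambda_l^{(s)}=\mu_l$. Subtract $1$ from $\lambda_l^{(m)}$ for $s\le m\le n$. The result is a pattern with top $\mu-\mathbf e_l$. For fixed $s$ this map is injective, and it divides the monomial by $b_s$. It remains to show that the product of the weights changes by a bounded factor.

The step into level $s$ changes in one entry, so Lemma 2.1(a) applies to it. In a later step $m\to m+1$, the two $l$th entries have a common value $y$, equal to $\mu_l$ before the operation and to $\mu_l-1$ after it. Thus $\Delta_{lj}=0$ for all $j$. The other terms of (2.1) involving these entries sum to $Y_{m+1}-Y_m$, where
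$$Y_m=\sum_{i<l}(\phi_{l-i-1}-\phi_{l-i})(\lambda_i^{(m)}-y).$$
The $Y_m$ are bounded, and the sum over $m$ telescopes. ∎

**Lemma 9.2.** *For $\lambda\in\mathbb{GT}_N$ let $E_k$ be the event $\lambda^{(k)}=\lambda^{[k]}$. There are $c_0>0$ and a sequence $\varepsilon_B\to0$, independent of $\lambda$ and $N$, such that*
$$\mathbb P_\lambda\Bigl(\bigcup_{B\le k\le B^2}E_k\Bigr)\ge1-\varepsilon_B\qquad(B^2\le N),\tag{9.1}$$
$$\mathbb P_\lambda(E_k)\ge c_0\qquad(k\le N).\tag{9.2}$$

*Proof.* Since $\lambda_i^{(k)}\le\lambda_i$, the event $E_k$ says that $w_1+\dots+w_k=|\lambda^{[k]}|$. By the symmetry of $P_\lambda$, we may generate $(w_n)$ with the variables in reverse order. That is, take a Markov chain $\lambda=\mu^0\succ\mu^1\succ\cdots$, put $w_k=|\mu^{k-1}|-|\mu^k|$, and let the transition probabilities be proportional to
$$\psi_{\mu^{k-1}/\mu^k}\,a_k^{w_k}P_{\mu^k}(a_{k+1},\dots,a_N).$$
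Let $X_k$ be the largest $l$ with $\mu_l^k>\mu_{l+1}^{k-1}$, or $0$ if there is none. If $X_i\le k-i$ for all $i\le k$, then $\mu^k=(\lambda_{k+1},\dots,\lambda_N)$, and $E_k$ occurs.

Condition on the chain up to $\sigma=\mu^{k-1}$, and put $b=(a_{k+1},\dots,a_N)$. Compare each $\mu^k$ having $\mu_l^k>\sigma_{l+1}$ with $\mu^k-\mathbf e_l$. By Lemmas 2.1(a) and 9.1, such $\mu^k$ have total probability at most $C\sum_{j\ge k+l}a_j/a_k$. Hence
$$\Pr(X_k\ge l\mid\text{past})\le Cr^l.$$

Next, $\psi_{\sigma/\mu}\le C\chi_{\mu/\hat\sigma}$ by Lemma 2.1(a). The Pieri rule therefore gives
$$P_\sigma(a_k,b)\le Ca_k^{\sigma_1}P_{\hat\sigma}(b)\prod_{j\ge1}H(r^j).$$
The transition to $\hat\sigma$ has weight $a_k^{\sigma_1}P_{\hat\sigma}(b)$. So $\Pr(X_k=0\mid\text{past})\ge c$ for some $c>0$. This proves (9.2) with
$$c_0=\prod_{l\ge1}\max(c,1-Cr^l)>0.$$

For (9.1), consider for $j=1,\dots,B$ the event that $X_i\le jB-i$ for all $(j-1)B<i\le jB$. Given the earlier blocks, it has probability at least $c_0$. It implies $E_{jB}$ unless $X_i>jB-i$ for some $i\le(j-1)B$, which has probability at most $Cr^B$. So we may take $\varepsilon_B=(1-c_0)^B+CBr^B$. ∎

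*Proof of Theorem C.* Let $\mathbb P$ be extreme. The entries $\lambda_i^{(N)}$ are nondecreasing in $N$, and their limits $\nu_i\le+\infty$ are deterministic by tail triviality. Apply (9.2) conditionally on $\lambda^{(N)}$ and let $N\to\infty$. This gives
$$\mathbb P(\lambda^{(k)}=\nu^{[k]})\ge c_0.$$
So all $\nu_i$ are finite, and $c_0\mathbb P_{\nu^{[k]}}\le\mathbb P$ on the first $k$ levels.

The measures $\mathbb P_{\nu^{[k]}}$ are therefore tight. Each limit point is a Gibbs measure bounded by $\mathbb P/c_0$, so it equals $\mathbb P$ by extremality. Thus $\mathbb P=\lim_k\mathbb P_{\nu^{[k]}}$, and an extreme measure is determined by its sequence $\nu$.

Now let $\nu$ be any nonincreasing integer sequence, and suppose $\lambda_i(N)\to\nu_i$ for all $i$. On the event in (9.1), the first $B$ levels have all their entries in $[\lambda_{B^2}(N),\lambda_1(N)]$. On the same event, $\lambda_i^{(n)}=\lambda_i(N)$ for $i\le B$ and $B^2\le n\le N$.

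Hence the measures $\mathbb P_{\lambda(N)}$ are tight, and under every limit point $\lambda_i^{(n)}\to\nu_i$ almost surely. Almost every extreme component of such a limit point has this same sequence $\nu$. So an extreme measure with sequence $\nu$ exists, and by the uniqueness just proved, $\mathbb P_{\lambda(N)}$ converges to it.

Finally, suppose $\lambda(N)$ is regular. Tightness and (9.2) show that each $\lambda_i(N)$ is bounded. All subsequential limits $\nu$ give the same measure, so they coincide. ∎
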